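\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=.75in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}{Example}[section]

\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\hf}{\widehat{f}}

\begin{document}

\title{A Ribe theorem for spreading models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove an asymptotic counterpart of Ribe's rigidity theorem. Suppose that a Banach space $X$ coarse Lipschitz embeds into $Y$, where $Y$ is superreflexive or, more generally, $X$ has the weak Banach-Saks property and $Y$ is reflexive and asymptotically uniformly convex. Then every spreading model and every asymptotic model generated by weakly null sequences in $X$ appears in the asymptotic structure of $Y$, with no loss in distortion. In particular, a space with a subsymmetric basis coarse Lipschitz embeds into a reflexive Orlicz sequence space only if it embeds linearly. The asymptotic structure of $Y$ cannot be replaced by its spreading models: for $1<p<r<\infty$, we embed $\ell_r$ into a superreflexive space whose only spreading model is $\ell_p$. We also prove that a non-trivial subsequential upper estimate on $X$ makes lower tree estimates pass from $Y$ to $X$ when both spaces are reflexive. It follows that the class of separable, reflexive, asymptotic-$\ell_p$ spaces, $1<p<\infty$, is stable under uniform homeomorphisms.
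\end{abstract}

\maketitle

\section{Introduction}

Much of the nonlinear theory of Banach spaces rests on the fact that the large scale geometry of a space remembers its finite dimensional subspaces. Let us recall that a map $f:X\to Y$ between real Banach spaces is a \emph{coarse Lipschitz embedding with distortion} $D$ if, after multiplying $f$ by a positive constant, there is $B\geqslant 0$ such that
\begin{equation}\label{cl}
\|x-x'\|-B\leqslant \|f(x)-f(x')\|\leqslant D\|x-x'\|+B\qquad (x,x'\in X).
\end{equation}
Every uniform homeomorphism is such a map. The following is Ribe's theorem \cite{R} (see also \cite{HM}).

\begin{theorem} If $X$ coarse Lipschitz embeds into $Y$, then there is $C$ such that every finite dimensional subspace of $X$ is $C$-isomorphic to a subspace of $Y$.
\label{ribe}
\end{theorem}

One would like to know how much the large scale geometry remembers about weakly null sequences. Baudier and Lancien point out in the introduction of \cite{BL} that no asymptotic analogue of Theorem \ref{ribe} is known. The available general results are estimates. Given normalized, weakly null sequences $(u^i_n)_{n=1}^\infty$, $i\in\nn$, in $X$, we can pass to subsequences so that the formula
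\begin{equation}\label{model}
\Bigl\|\sum_{i=1}^k a_ie_i\Bigr\|=\lim_{n_1\to\infty}\ldots\lim_{n_k\to\infty}\Bigl\|\sum_{i=1}^k a_iu^i_{n_i}\Bigr\|
\end{equation}
defines a norm. We call $(e_i)_{i=1}^\infty$ an \emph{asymptotic model} of $X$ \cite{HO}, and a \emph{spreading model} of $X$ if all of the sequences coincide. Thus our models are always generated by weakly null sequences. Part $(i)$ of the next theorem is due to Kalton and Randrianarivony \cite{KR} and part $(ii)$ to Kalton \cite{K13}. Here $\|\cdot\|_{\overline{\rho}_Y}$ and $\|\cdot\|_{\overline{\delta}_Y}$ are the Orlicz gauges defined by the moduli of asymptotic uniform smoothness and convexity of $Y$.

\begin{theorem} If $X$ coarse Lipschitz embeds into a reflexive space $Y$, then there is $C$ such that for every spreading model $(e_i)_{i=1}^\infty$ of $X$,
\begin{enumerate}[(i)]
\item $\|\sum_i a_ie_i\|\leqslant C\|a\|_{\overline{\rho}_Y}$ for every $a\in c_{00}$,
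\item $\|a\|_{\overline{\delta}_Y}\leqslant C\|\sum_i a_ie_i\|$ for every $a\in c_{00}$ with entries in $\{0,1\}$.
\end{enumerate}
\label{KR}
\end{theorem}

We will show that the models themselves are transferred to $Y$. The appropriate receptacle is the asymptotic structure of Maurey, Milman, and Tomczak-Jaegermann \cite{MMT}. Consider the game of $k$ rounds in which, in round $i$, one player names a closed, finite codimensional subspace $Y_i$ of $Y$ and the other answers with $y_i\in Y_i$. We say $(e_i)_{i=1}^\infty$ is $D$-\emph{asymptotically represented} in $Y$ if for every $k\in\nn$ and $\delta>0$, the second player can ensure that
\begin{equation}\label{rep}
(1-\delta)\Bigl\|\sum_{i=1}^k a_ie_i\Bigr\|\leqslant \Bigl\|\sum_{i=1}^k a_iy_i\Bigr\|\leqslant (D+\delta)\Bigl\|\sum_{i=1}^k a_ie_i\Bigr\|\qquad (a\in\rr^k).
\end{equation}
As in \cite{BCF}, a weakly null sequence is $1$-\emph{weakly null} if none of its subsequences generates a spreading model equivalent to the $\ell_1$ basis. All weakly null sequences in $X$ are of this kind precisely when $X$ has the weak Banach-Saks property. We abbreviate ``asymptotically uniformly convex''\ to AUC.

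We can now state the main theorem.

\begin{theorem} Let $Y$ be a reflexive space with an equivalent AUC norm, and suppose that $X$ coarse Lipschitz embeds into $Y$ with distortion $D$. Then every asymptotic model of $X$ generated by $1$-weakly null sequences is $D$-asymptotically represented in $Y$.
\label{main}
\end{theorem}

Some hypothesis on $Y$ is needed, since every separable space bi-Lipschitz embeds into $c_0$ \cite{A}. If $Y$ is superreflexive, then so is $X$ by Theorem \ref{ribe}, and all hypotheses hold automatically. Letting the first player name tail subspaces, we obtain the following.

\begin{corollary} If $X$ coarse Lipschitz embeds into a superreflexive space $Y$ with distortion $D$, then every asymptotic model of $X$ is $D$-asymptotically represented in $Y$. If $Y$ has a basis, the vectors in \eqref{rep} can be taken to be successive blocks.
\label{super}
\end{corollary}

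For spaces with subsymmetric bases, this is Ribe's theorem with block finite representability in place of finite representability. For Orlicz spaces it gives a linear embedding. The earlier nonlinear results on these spaces that we know of, such as \cite{BM}, compare numerical indices.

\begin{corollary} A Banach space with a subsymmetric basis coarse Lipschitz embeds into a reflexive Orlicz sequence space $\ell_M$ if and only if it is isomorphic to a subspace of $\ell_M$.
\label{orlicz}
\end{corollary}

It is natural to expect that a spreading model of $X$ reappears in the spreading models of $Y$. This is false, so the form of the conclusion of Theorem \ref{main} is not an artifact of the proof.

\begin{theorem} Fix $1<p<r<\infty$. There is a superreflexive space $Y$ with an unconditional basis such that $\ell_r$ coarse Lipschitz embeds into $Y$, while every asymptotic model of $Y$ is isometrically equivalent to the $\ell_p$ basis.
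\label{sharp}
\end{theorem}

We do not know whether the asymptotic models of $X$ in Theorem \ref{main} can be replaced by the whole asymptotic structure of $X$, which is generated by trees. We can, however, transfer lower estimates on trees. This requires the Ces\`aro means of weakly null sequences to tend to zero at a uniform rate. The uniformity of subsequential upper estimates was studied by Knaust and Odell \cite{KO}, Freeman \cite{F}, and Brixey, Causey, and Frankart \cite{BCF}. We use the following case of \cite[Theorem 1.6]{BCF}. As usual, $(g_i)$ $C$-\emph{dominates} $(e_i)$ if $\|\sum a_ie_i\|\leqslant C\|\sum a_ig_i\|$ for all $a\in c_{00}$.

\begin{theorem} If a subsymmetric basis $(g_i)_{i=1}^\infty$ dominates every spreading model of $X$, then it $C$-dominates all of them for a single constant $C$.
\label{BCF}
\end{theorem}

Let $(h_i)_{i=1}^k$ be normalized and $1$-unconditional. We say a space satisfies \emph{lower $(h_i)_{i=1}^k$ tree estimates with constant} $C$ if for each $\ee>0$, every normalized, weakly null tree of height $k$ in it has a branch which $(C+\ee)$-dominates $(h_i)_{i=1}^k$.

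\begin{theorem} Let $X$ and $Y$ be reflexive, and suppose that $X$ coarse Lipschitz embeds into $Y$ with distortion $D$. Assume that some subsymmetric basis, not equivalent to the $\ell_1$ basis, dominates every spreading model of $X$. If $Y$ satisfies lower $(h_i)_{i=1}^k$ tree estimates with constant $C$, then $X$ satisfies them with constant $8CD$.
\label{trees}
\end{theorem}

Godefroy, Lancien, and Zizler \cite[Problem 3]{GLZ} asked whether a space which coarse Lipschitz embeds into an AUC space has an equivalent AUC norm. Part $(i)$ below gives a positive answer when the target is reflexive and the domain has non-trivial type.

\begin{corollary} Let $X$ and $Y$ be separable, with $Y$ reflexive.
\begin{enumerate}[(i)]
\item If $Y$ is AUC, and $X$ has non-trivial type and coarse Lipschitz embeds into $Y$, then $X$ has an equivalent AUC norm.
\item If $Y$ is asymptotic-$\ell_p$, $1<p<\infty$, and $X$ is uniformly homeomorphic to $Y$, then $X$ is reflexive and asymptotic-$\ell_p$.
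\end{enumerate}
\label{stable}
\end{corollary}

Let us describe the proof of Theorem \ref{main}. Differentiating $f$ on the span of $u^1_{n_1},\ldots,u^k_{n_k}$, as in the proof of Theorem \ref{ribe}, produces vectors $y_1,\ldots,y_k$ with the correct norms. They can fail to be asymptotic for two reasons: $y_i$ need not tend weakly to zero as $n_i\to\infty$, and it may depend on $n_{i+1},\ldots,n_k$. We remove both defects by choosing the point of differentiation. For the first, we surround $u^i_{n_i}$ with a long linear combination of other terms of the same sequence, designed so that changing the coefficient of $u^i_{n_i}$ nearly amounts to a shift of indices. Weak limits cannot detect such a shift. For the second, we make the later sequences act on a much smaller scale than the earlier ones. Asymptotic uniform convexity shows that only a small proportion of the available scales can influence $y_i$. The use of iterated weak limits comes from \cite{KR}, the selection of a scale is in the spirit of Bourgain \cite{B}, and the final differentiation is that of Heinrich and Mankiewicz \cite{HM}.

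Theorems \ref{main}, \ref{sharp}, and \ref{trees} are proved in Sections 3, 4, and 5, respectively. The last section compares Theorem \ref{main} with Theorem \ref{KR} and contains the proof of Corollary \ref{orlicz}.

\section{Preliminaries}

Throughout, $\uu$ is a fixed free ultrafilter on $\nn$, and $\lim_n$ denotes the limit along $\uu$. For $\bn=(n_1,\ldots,n_m)$, we write $\lim_{\bn}$ for $\lim_{n_1}\ldots\lim_{n_m}$. This is the limit along the product ultrafilter $\uu^m$. A basis is \emph{subsymmetric} if it is seminormalized, unconditional, and equivalent to each of its subsequences. The next facts are standard (see \cite{BeL}).

\begin{proposition}\begin{enumerate}[(i)]
\item Every bounded sequence $(u_n)_{n=1}^\infty$ has a subsequence along which the limits $\lim_{\bn}\|\sum_{l=1}^m a_lu_{n_l}\|$ are attained as ordinary iterated limits. If the space is reflexive and $u_n\to 0$ weakly along $\uu$, the subsequence can be taken weakly null.
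\item A spreading model is subsymmetric.
\item If $(g_i)_{i=1}^\infty$ is subsymmetric and not equivalent to the $\ell_1$ basis, then $\frac1m\|\sum_{i=1}^m g_i\|\to 0$.
\end{enumerate}
\label{facts}
\end{proposition}

For a reflexive space $Y$, let $\widehat{Y}$ be the space of bounded $Y$-valued functions of the variables $n_1,n_2,\ldots\in\nn$ which depend on only finitely many of them. We give it the seminorm
$$\|G\|_\uu=\lim_{\bn}\|G(\bn)\|.$$
For $m\geqslant 0$, let $E_mG$ be the function of $n_1,\ldots,n_m$ obtained by taking the iterated weak limit of $G$ in the remaining variables. The maps $E_m$ are linear, $E_lE_m=E_{\min\{l,m\}}$, and $\|E_mG\|_\uu\leqslant \|G\|_\uu$ by weak lower semicontinuity.

The space $Y$ is AUC if for every $t>0$,
$$\overline{\delta}_Y(t)=\inf_{y\in S_Y}\ \sup_{\dim Y/Z<\infty}\ \inf_{z\in S_Z}\|y+tz\|-1>0.$$
Uniformly convex spaces are AUC. We use the modulus only through the following property: if $\|y\|=1$ and a bounded family $(z_\omega)$ tends weakly to zero along an ultrafilter, with $\lim_\omega\|z_\omega\|\geqslant t$, then $\lim_\omega\|y+z_\omega\|\geqslant 1+\overline{\delta}_Y(t)$.

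\begin{lemma} Let $Y$ be reflexive with an equivalent AUC norm. For any $C,\eta>0$, there is $J\in\nn$ such that whenever $G\in\widehat{Y}$, $\|G\|_\uu\leqslant C$, and $m_0\leqslant \ldots\leqslant m_J$,
$$\frac1J\sum_{j=1}^J\|(E_{m_j}-E_{m_{j-1}})G\|_\uu\leqslant \eta.$$
\label{auc}
\end{lemma}

\begin{proof} The statement is invariant under renorming, so we assume $Y$ is AUC. Let $\tau=\eta/2$ and $\gamma=\frac{\tau}{3}\min\{1,\overline{\delta}_Y(\tau/(C+1))\}$. Suppose that $\|y\|\leqslant C+1$ and $(z_\omega)$ is as above, with $\lim_\omega\|z_\omega\|\geqslant\tau$. Then $\lim_\omega\|y+z_\omega\|\geqslant\|y\|+\gamma$. This follows from the triangle inequality if $\|y\|\leqslant\tau/3$, and from the property of the modulus otherwise.

Let $G_j=E_{m_j}G$. The numbers $\|G_j\|_\uu$ are non-decreasing and at most $C$. If $\|G_j-G_{j-1}\|_\uu>\tau$, then for $\uu^{m_{j-1}}$-almost all values of the first $m_{j-1}$ variables, the preceding paragraph applies with $y=G_{j-1}$ and $z_\omega=G_j-G_{j-1}$, where $\omega$ consists of the remaining variables. Hence $\|G_j\|_\uu\geqslant\|G_{j-1}\|_\uu+\gamma$. There are therefore at most $C/\gamma$ such $j$, and the average in question is at most $\tau+2C^2/(\gamma J)$.
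\end{proof}

The next lemma is a form of the differentiation argument of \cite{HM}.

\begin{lemma} Let $N$ be a norm on $\rr^k$, let $Z$ be a normed space, and let $\gamma_1,\ldots,\gamma_k:[0,1]\to Z$. Suppose that $G(x)=\sum_{i=1}^k\gamma_i(x_i)$ satisfies
$$N(x-x')\leqslant\|G(x)-G(x')\|\leqslant DN(x-x')\qquad(x,x'\in[0,1]^k).$$
Then for any $\delta>0$, there exist $z_i\in\operatorname{span}\gamma_i([0,1])$ such that $(1-\delta)N(a)\leqslant\|\sum_{i=1}^k a_iz_i\|\leqslant DN(a)$ for all $a\in\rr^k$.
\label{diff}
\end{lemma}

\begin{proof} Each $\gamma_i$ is Lipschitz. Choose $(\phi_m)_{m=1}^\infty\subset B_{Z^*}$ such that $\|z\|=\sup_m\phi_m(z)$ on the separable space spanned by their ranges, and let $g_m=\phi_m\circ G$. For $a\in\rr^k$, put $\sigma_a=\sup_m\nabla g_m\cdot a$. This function is defined almost everywhere, and $|\sigma_a|\leqslant DN(a)$. On almost every line parallel to $a$,
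$$\tau N(a)\leqslant\sup_m\bigl(g_m(x+\tau a)-g_m(x)\bigr)\leqslant\int_0^\tau\sigma_a(x+sa)\,ds,$$
so $\sigma_a\geqslant N(a)$ almost everywhere. Fix $x\in(0,1)^k$ such that each $g_m$ is differentiable at $x$ and $\sigma_a(x)\geqslant N(a)$ for all rational $a$. For small $s>0$, let
$$T_sa=\sum_{i=1}^k a_i\frac{\gamma_i(x_i+s)-\gamma_i(x_i)}{s}.$$
Then $\phi_m(T_sa)$ is the mean of $\nabla g_m\cdot a$ over $x+[0,s]^k$, so $\|T_sa\|\leqslant DN(a)$. Also, $\phi_m(T_sa)\to\nabla g_m(x)\cdot a$ as $s\to0$, so $\liminf_{s\to 0}\|T_sa\|\geqslant N(a)$ for rational $a$. Using a finite net, we see that the images of the unit vectors under $T_s$ have the required property for small $s$.
\end{proof}

\section{Proof of Main Theorem}

In this section, $Y$ is reflexive with an equivalent AUC norm, $f$ satisfies \eqref{cl}, and $k\in\nn$ is fixed. The normalized, $1$-weakly null sequences $(u^i_n)_{n=1}^\infty$, $1\leqslant i\leqslant k$, are also fixed, and $N(a)$ denotes the norm in \eqref{model}. We write $\mathbf{e}_l$ for the $l^{th}$ coordinate vector.

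A \emph{letter} is a pair $(\theta,i)$ consisting of a \emph{coefficient} $\theta\in\rr$ and a \emph{row} $1\leqslant i\leqslant k$. A \emph{word} $w=(\theta_1,i_1)\ldots(\theta_m,i_m)$ is a finite, possibly empty, sequence of letters. We let
$$|w|=m,\qquad\|w\|_1=\sum_{l=1}^m|\theta_l|,\qquad w(\bn)=\sum_{l=1}^m\theta_lu^{i_l}_{n_l},$$
and we let $\hf(w)\in\widehat{Y}$ be the function $\bn\mapsto f(w(\bn))$. Juxtaposition of words denotes concatenation, and $\lambda w$ is obtained from $w$ by multiplying each coefficient by $\lambda$. By \eqref{cl},
\begin{equation}\label{tail}
\|\hf(ww')-\hf(w)\|_\uu\leqslant D\|w'\|_1+B.
\end{equation}

We write $w\sim_\ee w'$ if by inserting letters with coefficient zero into $w$ and $w'$ we can obtain words $\widetilde{w},\widetilde{w}'$ of equal length with $\lim_{\bn}\|\widetilde{w}(\bn)-\widetilde{w}'(\bn)\|\leqslant\ee$. In this case $xwy\sim_\ee xw'y$ for all words $x,y$, and $\lambda w\sim_{\lambda\ee}\lambda w'$ for $\lambda>0$. Inserting a letter with coefficient zero into $w$ does not change $E_{|x|}\hf(xw)$, since it only introduces a limit in a variable on which nothing depends. Consequently, for any word $x$,
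\begin{equation}\label{shift}
w\sim_\ee w'\quad\Longrightarrow\quad\bigl\|E_{|x|}\bigl(\hf(xw)-\hf(xw')\bigr)\bigr\|_\uu\leqslant D\ee+B.
\end{equation}

The first lemma provides a context in which weak limits cannot read the value of a letter. It is the only place where $1$-weak nullity is used.

\begin{lemma} Fix $1\leqslant i\leqslant k$, a finite set $A\subset\rr$, and $\ee>0$. There are words $v,v'$ such that for each $\theta\in A$, there is a word $w_\theta$ with
$$v\,(\theta,i)\,v'\sim_\ee w_\theta\sim_\ee v\,(0,i)\,v'.$$
\label{hide}
\end{lemma}

\begin{proof} Let $\sigma(m)=\max_{1\leqslant j\leqslant k}\lim_{\bn}\|\frac1m\sum_{l=1}^mu^j_{n_l}\|$. By Proposition \ref{facts}, $\sigma(m)\to0$. We first show that for each word $w$, there are words $x,x'$ with $xw\sim_\ee x$ and $wx'\sim_\ee x'$. Choose $m$ with $\|w\|_1\sigma(m)\leqslant\ee$ and let
$$x=\bigl(\tfrac1m w\bigr)\bigl(\tfrac2m w\bigr)\ldots\bigl(\tfrac mm w\bigr).$$
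The words $xw$ and $(0w)x$ have the same rows. Their letterwise difference consists of $m$ copies of $\frac1mw$ followed by $0w$. Grouping together the $m$ copies of each letter of $w$, we see that the limiting norm of this difference is at most $\|w\|_1\sigma(m)$. Thus $xw\sim_\ee x$. For $x'$, we take the same $m$ factors in the reverse order.

We now induct on $|A|$, starting with empty words when $A=\varnothing$. Suppose that $v,v'$ work for $A$, and let $\theta\notin A$. Put $w=v(\theta,i)v'$ and $w'=v(0,i)v'$, and choose $x,x'$ with $xw\sim_\ee x$ and $w'x'\sim_\ee x'$. Then
$$xwx'\sim_\ee xx'\sim_\ee xw'x'.$$
So the pair $xv,v'x'$ works for $\theta$. It still works for the members of $A$, because $\sim_\ee$ is preserved by concatenation.
\end{proof}

The next proposition is the core of the argument. It produces a copy of a large grid whose edges in different directions nearly lie in different, successive blocks of variables.

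\begin{proposition} For any $M\in\nn$ and $0<\ee<1$, there exist integers $0=c_0<c_1<\ldots<c_k$ and a map $F:\mathbb{Z}^k\to\widehat{Y}$ such that, with $\Pi_l=E_{c_l}-E_{c_{l-1}}$,
\begin{enumerate}[(i)]
\item $N(a-a')-\ee\leqslant\|F(a)-F(a')\|_\uu\leqslant DN(a-a')+\ee$ for all $a,a'\in\mathbb{Z}^k$,
\item $\|(I-\Pi_l)(F(a+\mathbf{e}_l)-F(a))\|_\uu\leqslant2\ee$ for all $a\in\{0,\ldots,M\}^k$ and $1\leqslant l\leqslant k$.
\end{enumerate}
\label{grid}
\end{proposition}

\begin{proof} \emph{Choice of parameters.} We define integers $M_i$ and finite, non-empty sets of words $\mathcal{T}_i$ by backward recursion. The set $\mathcal{T}_i$ will list, up to scaling, all possible continuations of the construction after stage $i$. Let $M_k=M+1$, and let $\mathcal{T}_k$ consist of the empty word. Given $M_i$ and $\mathcal{T}_i$ with $i\geqslant1$, put
$$\eta_i=\frac{\ee}{5|\mathcal{T}_i|M_i^i}.$$
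Let $J_i$ be given by Lemma \ref{auc} for $C=D+1$ and $\eta=\eta_i$. Let $K_i\geqslant2$ be a multiple of $M_i$ such that
\begin{equation}\label{gap}
4D\max_{z\in\mathcal{T}_i}\|z\|_1\leqslant\eta_iK_i,
\end{equation}
and let $M_{i-1}=2K_i^{J_i}$. Let $v_i,v_i'$ be given by Lemma \ref{hide} for row $i$, the set $A=\{0,\ldots,M_{i-1}\}$, and $\ee/(8D)$. Let $\mathcal{T}_{i-1}$ consist of all words
$$v_i\,(\theta,i)\,v_i'\,(K_i^{J_i-1}z_1)\ldots(K_i^{J_i-j}z_j),\qquad\theta\in A,\quad1\leqslant j\leqslant J_i,\quad z_1,\ldots,z_j\in\mathcal{T}_i.$$
When this recursion is complete, choose $\lambda_0>0$ with $B/\lambda_0\leqslant\frac12\min_i\eta_i$. In particular, $B/\lambda_0\leqslant\ee/10$.

\emph{The inductive statement.} For $i=1,\ldots,k$, we will choose $\lambda_i\geqslant\lambda_{i-1}$, integers $c_{i-1}<p_i\leqslant c_i$, and a word $W_i$ of length $c_i$ whose letter in position $p_l$ has row $l$ for each $l\leqslant i$. For $a\in\mathbb{Z}^i$, let $W_i^a$ be the result of adding $\lambda_ia_l$ to the coefficient in position $p_l$ for each $l\leqslant i$. We require that
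\begin{equation}\label{good}
\Bigl\|(I-\Pi_l)\frac{\hf\bigl(W_i^{a+\mathbf{e}_l}(\lambda_iz)\bigr)-\hf\bigl(W_i^a(\lambda_iz)\bigr)}{\lambda_i}\Bigr\|_\uu\leqslant2\ee
\end{equation}
for all $1\leqslant l\leqslant i$, $a\in\{0,\ldots,M_i-1\}^i$, and $z\in\mathcal{T}_i$. We begin with the empty word $W_0$, for which there is nothing to check.

Assume that stage $i-1$ is complete. Write $\lambda=\lambda_{i-1}$, and drop the subscript from $\eta_i$, $J_i$, and $K_i$. For $a\in\mathbb{Z}^i$ and a word $y$, define
$$U^a=W_{i-1}^{(a_1,\ldots,a_{i-1})}\bigl(\lambda(v_i\,(a_i,i)\,v_i')\bigr),\qquad G_y(a)=\lambda^{-1}\hf\bigl(U^a(\lambda y)\bigr).$$
For $s\in\nn$, let $\partial_sG(a)=(G(a+s\mathbf{e}_i)-G(a))/s$. Finally, for $1\leqslant j\leqslant J$, let
$$s_j=K^{J-j},\qquad Q=\{0,\ldots,K^J-1\}^i,\qquad Q_j=\{a\in Q:s_j\text{ divides }a_i\}.$$

\emph{Choice of a scale.} We append, at each scale in turn, the continuation which has the greatest influence on the increments in direction $\mathbf{e}_i$. Let $y_0$ be the empty word and $m_0=|U^0|$. Given $y_{j-1}$ and $m_{j-1}$, let
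$$\beta_j(a,z)=\bigl\|(I-E_{m_{j-1}})\partial_{s_j}G_{y_{j-1}(s_jz)}(a)\bigr\|_\uu\qquad(a\in Q_j,\ z\in\mathcal{T}_i).$$
Choose $z_j\in\mathcal{T}_i$ for which the average of $\beta_j(\cdot,z_j)$ over $Q_j$ is largest, and denote this average by $\overline{\beta}_j$. Put $y_j=y_{j-1}(s_jz_j)$ and $m_j=m_0+|y_j|$.

Let $H=G_{y_J}$. Since $\sum_{j<j'\leqslant J}s_{j'}\leqslant2s_j/K$, \eqref{tail} and \eqref{gap} give
$$\|H(a)-G_{y_j}(a)\|_\uu\leqslant\eta s_j/2+B/\lambda\leqslant\eta s_j\qquad(a\in\mathbb{Z}^i).$$
The values of $G_{y_j}$ depend only on the first $m_j$ variables. Hence, with $R_j=E_{m_j}-E_{m_{j-1}}$, which has norm at most $2$,
\begin{align*}
\beta_j(a,z_j)=\|R_j\partial_{s_j}G_{y_j}(a)\|_\uu&\leqslant4\eta+\|R_j\partial_{s_j}H(a)\|_\uu\\
&\leqslant4\eta+\frac1{s_j}\sum_{\tau=0}^{s_j-1}\|R_j\partial_1H(a+\tau\mathbf{e}_i)\|_\uu.
\end{align*}
As $a$ runs over $Q_j$ and $0\leqslant\tau<s_j$, the point $a+\tau\mathbf{e}_i$ runs once over $Q$. Also, $\|\partial_1H(a)\|_\uu\leqslant D+1$ for every $a$. By the choice of $J$,
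$$\frac1J\sum_{j=1}^J\overline{\beta}_j\leqslant4\eta+\frac1{|Q|}\sum_{a\in Q}\frac1J\sum_{j=1}^J\|R_j\partial_1H(a)\|_\uu\leqslant5\eta.$$
Fix $j$ with $\overline{\beta}_j\leqslant5\eta$. By the maximality of $z_j$, the average of $\sum_{z\in\mathcal{T}_i}\beta_j(\cdot,z)$ over $Q_j$ is at most $5\eta|\mathcal{T}_i|$. Since $s_jM_i$ divides $K^J$, the set $Q_j$ is a disjoint union of grids of the form $a^0+s_j\{0,\ldots,M_i-1\}^i$. The same bound holds for the average over one of these grids. For that grid,
\begin{equation}\label{small}
\beta_j(a^0+s_ja,z)\leqslant5\eta|\mathcal{T}_i|M_i^i=\ee\qquad(a\in\{0,\ldots,M_i-1\}^i,\ z\in\mathcal{T}_i).
\end{equation}
We define
$$\lambda_i=\lambda s_j,\qquad W_i=U^{a^0}(\lambda y_{j-1}),\qquad p_i=c_{i-1}+|v_i|+1,\qquad c_i=m_{j-1}.$$

\emph{Verification of \eqref{good}.} Fix $a\in\{0,\ldots,M_i-1\}^i$ and $z\in\mathcal{T}_i$. Let $b=a^0+s_ja\in Q$ and $y=y_{j-1}(s_jz)$. The quotient in \eqref{good} is
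$$\Delta=\frac{G_y(b+s_j\mathbf{e}_l)-G_y(b)}{s_j}.$$
Suppose first that $l<i$. Then $\Delta$ is the average of the differences $G_y(b+(\tau+1)\mathbf{e}_l)-G_y(b+\tau\mathbf{e}_l)$, $0\leqslant\tau<s_j$. The word $v_i(b_i,i)v_i'y$ belongs to $\mathcal{T}_{i-1}$, and the coordinates of $b+\tau\mathbf{e}_l$ are less than $M_{i-1}$. Thus each of these differences is one of the quotients controlled at stage $i-1$, and \eqref{good} follows by convexity.

Now suppose that $l=i$. By \eqref{small}, $\|\Delta-E_{c_i}\Delta\|_\uu\leqslant\ee$. The two words occurring in $\Delta$ agree in their first $c_{i-1}$ letters, and both $b_i$ and $b_i+s_j$ lie in $\{0,\ldots,M_{i-1}\}$. By the choice of $v_i$ and $v_i'$, the remaining parts of these words are joined by a chain of four relations $\sim_{\lambda\ee/(8D)}$. By \eqref{shift},
$$\|E_{c_{i-1}}\Delta\|_\uu\leqslant\frac{4(\lambda\ee/8+B)}{\lambda s_j}\leqslant\ee.$$
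Since $I-\Pi_i=(I-E_{c_i})+E_{c_{i-1}}$, this gives \eqref{good} and completes the induction.

Let $F(a)=\lambda_k^{-1}\hf(W_k^a)$. Item $(ii)$ is \eqref{good} for $i=k$. Since $p_1<\ldots<p_k$, we have $\lim_{\bn}\|W_k^a(\bn)-W_k^{a'}(\bn)\|=\lambda_kN(a-a')$, so item $(i)$ follows from \eqref{cl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Fix $\delta>0$. For $M\geqslant2$, apply Proposition \ref{grid} with $\ee=1/M$ to obtain $F_M$ and $\Pi_1^M,\ldots,\Pi_k^M$. Let $Z$ be the ultrapower of $\widehat{Y}$, that is, the space of bounded sequences $(V_M)_M$ in $\widehat{Y}$ with the seminorm $\lim_M\|V_M\|_\uu$, modulo its kernel. The sequences $(\Pi_i^M)_M$ induce bounded projections $P_i$ on $Z$, and $P_iP_l=0$ for $i\neq l$. Define $G:[0,1]^k\to Z$ by
$$G(x)=\Bigl(\frac{F_M(\lfloor Mx_1\rfloor,\ldots,\lfloor Mx_k\rfloor)-F_M(0)}{M}\Bigr)_M.$$
By Proposition \ref{grid}$(i)$, $N(x-x')\leqslant\|G(x)-G(x')\|\leqslant DN(x-x')$. If $x$ and $x'$ differ only in coordinate $i$, then summing at most $M$ increments in Proposition \ref{grid}$(ii)$ shows that $G(x)-G(x')\in P_iZ$. Since $G(0)=0$, it follows that $G=\sum_{i=1}^kP_iG$, and that $P_iG(x)$ depends only on $x_i$. Lemma \ref{diff} gives $z_i\in P_iZ$ with $(1-\delta)N(a)\leqslant\|\sum a_iz_i\|\leqslant DN(a)$.

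Represent $z_i$ by a sequence whose $M^{th}$ term lies in the range of $\Pi_i^M$. For a suitable $M$, these terms are functions $V_i$ in the range of $E_{c_i}-E_{c_{i-1}}$, where $0=c_0<\ldots<c_k$, such that
$$(1-2\delta)N(a)\leqslant\Bigl\|\sum_{i=1}^ka_iV_i\Bigr\|_\uu\leqslant(D+\delta)N(a)\qquad(a\in\rr^k).$$
By compactness of the sphere of $\rr^k$, the set $A$ of those $\bn\in\nn^{c_k}$ for which $(1-3\delta)N(a)\leqslant\|\sum a_iV_i(\bn)\|\leqslant(D+2\delta)N(a)$ for all $a$ belongs to $\uu^{c_k}$.

Call a member of $\nn^{c_i}$ \emph{admissible} if $\uu^{c_k-c_i}$-almost all of its extensions to length $c_k$ lie in $A$. The empty sequence is admissible, and for $i=k$ admissibility means membership in $A$. Suppose the second player has chosen an admissible member of $\nn^{c_{i-1}}$ and is presented with $Y_i$. Almost all extensions to length $c_i$ are admissible. Along $\uu^{c_i-c_{i-1}}$, the value of $V_i$ at these extensions tends weakly to zero, so its distance to $Y_i$ tends to zero. The player chooses an admissible extension for which this distance is very small, and plays a nearby $y_i\in Y_i$. Later choices do not alter the value of $V_i$. With sufficiently small perturbations, this strategy yields \eqref{rep} with $4\delta$ in place of $\delta$.
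\end{proof}

\section{Spreading models}

In the preceding proof, different vectors were produced at different scales, and the small scale vectors were allowed to depend on the large scale variables. We now turn this picture into an embedding. We cut a vector of $\ell_r$ into pieces according to the size of its tails, and store each piece at an address determined by the behavior of the vector at comparable and larger scales.

Fix $1<p<r<\infty$. Let $Y_0=\{0\}$ and
$$Y_j=\Bigl(\bigoplus_{n=0}^\infty(\ell_r^n\oplus_rY_{j-1})\Bigr)_{\ell_p},$$
where $\ell_r^0=\{0\}$. We identify $Y_{j-1}$ with the summand $n=0$ of $Y_j$, and let $Y$ be the completion of $\bigcup_jY_j$. Thus $Y$ is the $\ell_p$ sum of the spaces $\ell_r^n\oplus_rY_{j-1}$, $j,n\geqslant1$. Similar iterated sums are studied in \cite{BLMS}.

\begin{proposition} The space $Y$ is superreflexive and has a $1$-unconditional basis satisfying a lower $r$-estimate with constant $1$. Every asymptotic model of $Y$ is isometrically equivalent to the $\ell_p$ basis.
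\label{space}
\end{proposition}

\begin{proof} Since $Y$ is built from $\rr$ by $\ell_p$ and $\ell_r$ sums, its natural basis is $p$-convex and $r$-concave with constants $1$. This gives the first sentence \cite[Theorem 1.f.1]{LT2}. The property in the second sentence is unaffected by adding a finite dimensional summand, and it passes to $\ell_p$ sums \cite[Section 2.3]{BLMS}. It therefore holds for each $Y_j$ by induction, and then for $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}] In this proof, $C$ denotes constants depending only on $p$ and $r$. Let $\psi$ be the probability density on $[1,2]$ proportional to $((t-1)(2-t))^r$, and note that $|\psi'/\psi|^r\psi$ is bounded. For $j\geqslant1$, let $\psi_j(t)=2^{-j}\psi(2^{-j}t)$, which is supported on $I_j=[2^j,2^{j+1}]$. Fix non-negative $C^1$ functions $\chi_j$, $j\geqslant1$, supported on $[2^{j+1},2^{j+3}]$, such that $|\chi_j'|\leqslant C2^{-j}$, $\sum_j\chi_j\leqslant1$, and $\sum_j\chi_j=1$ on $[8,\infty)$.

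For finitely supported $x\in\ell_r$, let $t_0=\infty$ and $t_n=\sum_{m\geqslant n}|x_m|^r$ for $n\geqslant1$. Define
$$x^j=(\chi_j(t_n)x_n)_{n=1}^\infty,\qquad\pi_j(n)=\int_{t_{n+1}}^{t_n}\psi_j\quad(n\geqslant0).$$
Then $\pi_j$ is a probability distribution, $\|x^j\|^r\leqslant2^{j+3}$, and $\|x-\sum_jx^j\|^r\leqslant8$. If $\pi_j(n)>0$, then $t_{n+1}<2^{j+1}$, so $x^j\in\ell_r^n$. We can therefore define $f_0(x)=0$ and
$$f_j(x)=\bigl(\pi_j(n)^{1/p}(x^j,f_{j-1}(x))\bigr)_{n=0}^\infty\in Y_j.$$
When $2^j>\|x\|^r$, we have $\pi_j(0)=1$ and $f_j(x)=f_{j-1}(x)$. Let $f(x)$ be the eventual value of $f_j(x)$.

We first prove the lower estimate. Let $\alpha,\beta$ be non-negative unit vectors in $\ell_p$, let $u,w\in\ell_r$, and put $d=\|\alpha\otimes u-\beta\otimes w\|_{\ell_p(\ell_r)}$. Taking norms coordinatewise gives $\bigl\|\|u\|\alpha-\|w\|\beta\bigr\|\leqslant d$. Hence $\bigl|\|u\|-\|w\|\bigr|\leqslant d$, then $\|w\|\|\alpha-\beta\|\leqslant2d$, and finally
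\begin{equation}\label{three}
\|u-w\|=\|\alpha\otimes u-\alpha\otimes w\|\leqslant3d.
\end{equation}
Given finitely supported $x,y$, fix $J$ with $2^J>\|x\|^r,\|y\|^r$. Say a basis vector of $Y_J$ has \emph{level} $j$ if it belongs to a copy of one of the spaces $\ell_r^n$ introduced in the definition of $Y_j$. On the span of the vectors of level $j$, the norm is that of $\ell_p(\ell_r)$. The part of $f(x)$ of level $j$ is $\alpha\otimes x^j$, where $\alpha=(\prod_{i=j}^J\pi_i(n_i)^{1/p})_{n_j,\ldots,n_J}$ is a non-negative unit vector. By \eqref{three} and the lower $r$-estimate,
$$\Bigl(\sum_j\|x^j-y^j\|^r\Bigr)^{1/r}\leqslant3\|f(x)-f(y)\|.$$
Each coordinate lies in the support of at most four of the vectors $x^j-y^j$. It follows that $\|x-y\|\leqslant12\|f(x)-f(y)\|+16$.

It remains to show that $f$ is Lipschitz, after which it extends to $\ell_r$ by continuity. Fix a finitely supported $h$, and let a dot denote differentiation in the direction $h$. At a given point $x$, let $v$ be the continuous, piecewise linear function on $[0,\infty)$ with $v(0)=0$, $v'=rh_n/x_n$ on $(t_{n+1},t_n)$ whenever $n\geqslant1$ and $x_n\neq0$, and $v'=0$ on $(t_1,\infty)$. Then
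$$\dot{t}_n=v(t_n)\quad(n\geqslant1),\qquad\int_0^\infty|v'|^r\leqslant r^r\|h\|^r.$$
Let $\omega_j=\sup\{|v(t)|:t\leqslant2^{j+3}\}$. For $t\in I_{j+3}$, we have $\omega_j\leqslant\int_0^t|v'|$. By Hardy's inequality,
\begin{equation}\label{hardy}
\sum_j2^{j(1-r)}\omega_j^r\leqslant C\int_0^\infty\Bigl(\frac1t\int_0^t|v'|\Bigr)^rdt\leqslant C\|h\|^r.
\end{equation}
Since $\|\dot{x}^j\|\leqslant\|(\chi_j(t_n)h_n)_n\|+C2^{-j}2^{j/r}\omega_j$, we obtain
\begin{equation}\label{pieces}
\sum_j\|\dot{x}^j\|^r\leqslant C\|h\|^r.
\end{equation}

Let $S_1,S_2,\ldots$ be independent random variables, where $S_j$ equals $\dot{\pi}_j(n)/(p\pi_j(n))$ with probability $\pi_j(n)$. We have $\dot{\pi}_j(n)=\int_{t_{n+1}}^{t_n}(\psi_jv)'$ for every $n\geqslant0$. Applying Jensen's inequality on each of these intervals,
$$\mathbb{E}|S_j|^r\leqslant\int_{I_j}\Bigl|v'+v\frac{\psi_j'}{\psi_j}\Bigr|^r\psi_j\leqslant C2^{-j}\int_{I_j}|v'|^r+C2^{-jr}\omega_j^r.$$
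By \eqref{hardy},
\begin{equation}\label{scores}
\sum_j2^j\,\mathbb{E}|S_j|^r\leqslant C\|h\|^r.
\end{equation}
In particular, on a segment parallel to $h$, the continuous function $\pi_j(n)^{1/p}$ has a bounded derivative on the set where it is positive. So it is Lipschitz on the segment, and its derivative vanishes almost everywhere on its zero set. Only finitely many coordinates of $f$ are non-zero on the segment. Hence $f$ is absolutely continuous there, and the product rule applies at almost every point.

At such a point, since $p\leqslant r$, the definition of $f_j$ gives for every $c\in\rr$ that
$$\|\dot{f}_j+cf_j\|^r\leqslant\mathbb{E}\Bigl(\|\dot{x}^j+(c+S_j)x^j\|^r+\|\dot{f}_{j-1}+(c+S_j)f_{j-1}\|^r\Bigr).$$
Iterating this, starting from $c=0$ and a large $j$, we find that
$$\|\dot{f}\|^r\leqslant\sum_j\mathbb{E}\Bigl\|\dot{x}^j+\Bigl(\sum_{i\geqslant j}S_i\Bigr)x^j\Bigr\|^r.$$
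Put $b_i=(2^i\,\mathbb{E}|S_i|^r)^{1/r}$. By Minkowski's inequality and $\|x^j\|\leqslant C2^{j/r}$,
$$\|\dot{f}\|\leqslant\Bigl(\sum_j\|\dot{x}^j\|^r\Bigr)^{1/r}+C\Bigl(\sum_j\Bigl(\sum_{i\geqslant j}2^{-(i-j)/r}b_i\Bigr)^r\Bigr)^{1/r}.$$
Convolution with a summable sequence is bounded on $\ell_r$, so \eqref{pieces} and \eqref{scores} give $\|\dot{f}\|\leqslant C\|h\|$. Thus $f$ is Lipschitz. Together with Proposition \ref{space}, this proves the theorem.
\end{proof}

\section{Tree estimates}

A \emph{weakly null tree of height} $k$ is a bounded family $(u_t)$, indexed by the non-empty sequences $t$ of at most $k$ positive integers, such that $(u_{tn})_{n=1}^\infty$ is weakly null whenever $0\leqslant|t|<k$. Here $tn$ is $t$ followed by $n$. The \emph{branches} are the sequences $(u_{t|i})_{i=1}^k$ with $|t|=k$, where $t|i$ is the initial segment of $t$ of length $i$.

An infinite dimensional reflexive space $Z$ satisfies lower $(h_i)_{i=1}^k$ tree estimates with constant $C$ if and only if
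\begin{equation}\label{lower}
\Bigl\|\sum_{i=1}^k\|z_i\|_\uu h_i\Bigr\|\leqslant C\Bigl\|\sum_{i=1}^kz_i\Bigr\|_\uu\qquad\text{whenever }z_i\in(E_i-E_{i-1})\widehat{Z}.
\end{equation}
Indeed, the levels of a weakly null tree are such functions. Applying \eqref{lower} to their multiples, for a finite net of coefficients, shows that $\uu^k$-almost every branch has the required property. Conversely, the values of the $z_i$ lie in a separable subspace, whose ball is weakly metrizable. We can thus select from them, level by level, a weakly null tree on every branch of which the norms of the terms and of their sum are as close as we wish to the limits in \eqref{lower}. We then normalize, filling any level with $\|z_i\|_\uu=0$ with an arbitrary normalized, weakly null sequence.

\begin{proof}[Proof of Theorem \ref{trees}] We may assume that $X$, and hence $Y$, is infinite dimensional. Let $f$ satisfy \eqref{cl}. Fix $z_i\in(E_i-E_{i-1})\widehat{X}$, $1\leqslant i\leqslant k$, which we may assume take values in $B_X$. Write $u_t=z_{|t|}(t)$ and $s_t=\sum_{i=1}^{|t|}u_{t|i}$. Fix $b_1,\ldots,b_k\geqslant0$ with $\|\sum b_ih_i^*\|\leqslant1$, and note that each $b_i\leqslant1$. By \eqref{lower}, it suffices to show that
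\begin{equation}\label{goal}
\sum_{i=1}^kb_i\|z_i\|_\uu\leqslant8CD\Bigl\|\sum_{i=1}^kz_i\Bigr\|_\uu.
\end{equation}

Fix $\ee>0$. By Theorem \ref{BCF} and Proposition \ref{facts}, there is a single $m\in\nn$ such that
\begin{equation}\label{cesaro}
\lim_{n_1}\ldots\lim_{n_m}\Bigl\|\frac1m\sum_{l=1}^mu_{tn_l}\Bigr\|\leqslant\ee\qquad\text{for all }t\text{ with }|t|<k.
\end{equation}
Because $m$ does not depend on $t$, we can fix all scales in advance. Choose $\lambda_k>0$ with $B/\lambda_k\leqslant\ee$ and let $\lambda_i=m^{k-i}\lambda_k$. We will choose $x_t\in X$ and, for non-empty $t$, $w_t^*\in2B_{Y^*}$. With
$$v_t=\frac{f(x_t+\lambda_{|t|}s_t)-f(x_t)}{\lambda_{|t|}},\qquad y_t^*=\sum_{i=1}^{|t|}b_iw^*_{t|i},\qquad K=2k(D+1)+2,$$
we require for $|t|=i-1<k$ that $w_{tn}^*\to0$ weakly along $\uu$ and
\begin{equation}\label{gain}
\lim_ny_{tn}^*(v_{tn})\geqslant y_t^*(v_t)+\frac{b_i}{2}\lim_n\|u_{tn}\|-K\ee.
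\end{equation}

Let $x_\varnothing=0$, and suppose the choices for $t$ have been made. Consider the path
$$q_j=x_t+\lambda_i\sum_{l=1}^js_{tn_l},\qquad0\leqslant j\leqslant m.$$
By \eqref{cesaro}, the limiting distance from $q_m$ to $x_t+\lambda_{i-1}s_t$ is at most $\ee\lambda_{i-1}$. Since $\|y_t^*\|\leqslant2k$,
$$\frac1m\sum_{j=1}^m\lim_{n_1}\ldots\lim_{n_j}\frac{y_t^*(f(q_j)-f(q_{j-1}))}{\lambda_i}\geqslant y_t^*(v_t)-2k(D+1)\ee.$$
We can therefore fix $j$ and $n_1,\ldots,n_{j-1}$ so that, with $x_{tn}=q_{j-1}$ for all $n$,
$$\lim_ny_t^*(v_{tn})\geqslant y_t^*(v_t)-2k(D+1)\ee-\ee.$$
Let $v$ be the weak limit of $(v_{tn})_n$ along $\uu$. By \eqref{cl} and weak lower semicontinuity,
$$2\lim_n\|v_{tn}-v\|\geqslant\lim_n\lim_{n'}\|u_{tn}-u_{tn'}\|-\ee\geqslant\lim_n\|u_{tn}\|-\ee.$$
Choose $\phi_n\in B_{Y^*}$ norming $v_{tn}-v$, let $\phi$ be the weak limit of $(\phi_n)_n$ along $\uu$, and put $w_{tn}^*=\phi_n-\phi$. Then $\lim_nw_{tn}^*(v_{tn})=\lim_n\|v_{tn}-v\|$, and \eqref{gain} follows. This completes the construction.

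Let $V\in\widehat{Y}$ be the function $t\mapsto v_t$, $t\in\nn^k$. Then $\|V\|_\uu\leqslant D\|\sum z_i\|_\uu+\ee$. Since $w^*_{t|i}$ depends only on the first $i$ variables and tends weakly to zero in the $i^{th}$,
$$\lim_tw^*_{t|i}(v_t)=\lim_tw^*_{t|i}\bigl((E_i-E_{i-1})V(t)\bigr)\leqslant2\|(E_i-E_{i-1})V\|_\uu.$$
Combining this with \eqref{gain}, and with \eqref{lower} for $Y$,
\begin{align*}
\frac12\sum_{i=1}^kb_i\|z_i\|_\uu-kK\ee\leqslant\lim_ty_t^*(v_t)&\leqslant2\sum_{i=1}^kb_i\|(E_i-E_{i-1})V\|_\uu\\
&\leqslant2C\|V-E_0V\|_\uu\leqslant4C\Bigl(D\Bigl\|\sum_{i=1}^kz_i\Bigr\|_\uu+\ee\Bigr).
\end{align*}
Letting $\ee\to0$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}] $(i)$ A space of non-trivial type which coarsely embeds into a reflexive space is reflexive \cite{K07}. If $X$ has type $p>1$, then its spreading models, being unconditional, are dominated by the $\ell_p$ basis. Thus Theorem \ref{trees} applies. It remains to recall that a separable, reflexive space has an equivalent AUC norm if and only if for some $q<\infty$, it satisfies lower $\ell_q^k$ tree estimates with a constant independent of $k$ (\cite{KOS}, see also \cite{BL}).

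$(ii)$ A separable, reflexive space is asymptotic-$\ell_p$ precisely when it satisfies both lower and upper $\ell_p^k$ tree estimates with constants independent of $k$, upper estimates being defined analogously. The upper estimates define the class $\mathsf{A}_p$. This class is stable under uniform homeomorphisms, and its members have equivalent asymptotically uniformly smooth norms (see \cite{CFL} or \cite{BL}). A space which coarse Lipschitz embeds into a reflexive, asymptotically uniformly smooth space is reflexive \cite[Theorem 4.1]{BKL}. So $X$ is reflexive and lies in $\mathsf{A}_p$. In particular, its spreading models are dominated by the $\ell_p$ basis, and Theorem \ref{trees} supplies the lower estimates.
\end{proof}

\section{The theorems of Kalton and Randrianarivony}

Theorem \ref{KR} places the spreading models of $X$ between two bounds, and it does not distinguish among the bases which lie between them. We give two examples in which Theorem \ref{main} identifies exactly which bases can occur.

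\begin{example}\upshape Let $Y=\ell_{p_1}\oplus_\infty\ldots\oplus_\infty\ell_{p_d}$, where $1<p_1<\ldots<p_d<\infty$. Let $(e_i)_{i=1}^\infty$ be a spreading model of a space which coarse Lipschitz embeds into $Y$ with distortion $D$. To each block vector provided by Corollary \ref{super}, associate the norms of its $d$ components. Among sufficiently many blocks, we can find as many as we like for which these $d$-tuples nearly agree. Since $(e_i)_{i=1}^\infty$ is isometrically equivalent to its subsequences, compactness gives $c_1,\ldots,c_d\geqslant0$ with
$$\Bigl\|\sum_ia_ie_i\Bigr\|\leqslant\max_{1\leqslant j\leqslant d}c_j\|a\|_{p_j}\leqslant D\Bigl\|\sum_ia_ie_i\Bigr\|\qquad(a\in c_{00}).$$
Hence $(e_i)_{i=1}^\infty$ is equivalent to the $\ell_{p_j}$ basis for the least $j$ with $c_j>0$.

This contains the result of \cite{KR}, obtained there by a separate midpoint argument, that $\ell_r$ does not coarse Lipschitz embed into $\ell_p\oplus\ell_q$ for $1<p<r<q<\infty$. When $r\leqslant2$, the space $\ell_r$ satisfies the conclusions of both Theorem \ref{ribe} and Theorem \ref{KR} for this target. Thus the conclusion of Theorem \ref{main} does not follow from those two conclusions.
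\end{example}

\begin{example}\upshape Let $\ell_M$ be a reflexive Orlicz sequence space, with $M(1)=1$. Such a space is superreflexive. Let $C_{M,1}$ be the closed, convex hull in $C[0,1]$ of the functions $t\mapsto M(\lambda t)/M(\lambda)$, $0<\lambda<1$. This set is compact, because $M$ satisfies the $\Delta_2$ condition. Moreover, $\ell_\Phi$ is isomorphic to a subspace of $\ell_M$ for every $\Phi\in C_{M,1}$ \cite[Theorem 4.a.8]{LT1}.

Let $(e_i)_{i=1}^\infty$ be a spreading model of a space which coarse Lipschitz embeds into $\ell_M$. By Corollary \ref{super} and unconditionality, there is $K$ such that for each $k$, $(e_i)_{i=1}^k$ is $K$-equivalent to a normalized block sequence $(y_i)_{i=1}^k$ in $\ell_M$. The functions $M_i(t)=\sum_nM(t|y_i(n)|)$ belong to $C_{M,1}$, and
$$\Bigl\|\sum_{i=1}^ka_iy_i\Bigr\|=\inf\Bigl\{\rho\geqslant\|a\|_\infty:\sum_{i=1}^kM_i(|a_i|/\rho)\leqslant1\Bigr\}\qquad(a\neq0).$$
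Given $m$, we can take $k$ so large that $m$ of the functions $M_i$ lie within $1/m$ of a single $\Phi_m\in C_{M,1}$. The corresponding blocks are $K$-equivalent to $(e_i)_{i=1}^m$. Let $\Phi$ be a cluster point of $(\Phi_m)_{m=1}^\infty$. Passing to the limit for each fixed $a\in c_{00}$ shows that $(e_i)_{i=1}^\infty$ is $K$-equivalent to the canonical basis of $\ell_\Phi$. In particular, its closed span is isomorphic to a subspace of $\ell_M$.
\label{last}
\end{example}

\begin{proof}[Proof of Corollary \ref{orlicz}] Suppose that $X$ has a subsymmetric basis and coarse Lipschitz embeds into $\ell_M$. By Theorem \ref{ribe}, $X$ is superreflexive, so its basis is weakly null and equivalent to a spreading model of $X$. By Example \ref{last}, $X$ is isomorphic to a subspace of $\ell_M$. The converse is trivial.
\end{proof}

\end{document}
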